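# Cluster algebras for DT invariants of Calabi–Yau four quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quivers describing a non-compact Calabi–Yau 4-fold are related by triality, an operation of order three which replaces mutation. We construct the cluster algebras that it governs. They lie in lattice vertex algebras whose cocycle is the sign comparing DT4 orientations under direct sums. We first show that the descendent DT4 partition function of a framed quiver changes under triality by a monomial substitution followed by the exponential of one residue operator. We deduce that every cluster variable is a sum of virtual classes of quiver Grassmannians, and that it depends only on the corresponding object of the 3-Calabi–Yau cluster category. For acyclic quivers, cluster variables are in bijection with rigid indecomposable objects. Finally, we prove a Zamolodchikov periodicity theorem for triples of Dynkin diagrams.

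## 1 Introduction

### 1.1 Background and results

Virtual classes counting sheaves on Calabi–Yau 4-folds were constructed by Borisov–Joyce [BJ] and Oh–Thomas [OT], and they depend on orientations. For non-compact 4-folds, Bojko [Bo1] constructed orientations under a topological hypothesis and described the signs $\epsilon_{\alpha,\beta}$ comparing them under direct sums. These signs enter Joyce's vertex algebra. Wall-crossing in that algebra was conjectured in [GJT] and proved in [Bo2, BKLT].

In dimension three, many non-compact geometries are described by quivers, and the invariants of different quivers for one geometry are related by the cluster algebras of Fomin–Zelevinsky [FZ]. Cluster variables are generating functions of Euler characteristics of quiver Grassmannians, and they depend only on objects of a 2-Calabi–Yau cluster category [CC, Pa, DWZ, Na]. Keller [Ke2] used this to prove Zamolodchikov periodicity for pairs of Dynkin diagrams.

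In dimension four, mutation is replaced by the triality of Gadde–Gukov–Putrov [GGP]. Much of the surrounding structure is known: the generalized cluster complexes of Fomin–Reading [FR], higher cluster categories [Th, Zh, Gu], and mutation of graded quivers [BT, Op, FM]. The algebra has been missing. Carcamo–Franco [CF, §3] ask whether triality gives rise to a generalization of cluster algebras, and propose to look for it in the behaviour of 4-fold crystal partition functions.

The goal of this work is to construct these algebras and to prove the 4-fold versions of the theorems above. Laurent polynomials are replaced by differential Laurent polynomials, their product by the operator product, and Euler characteristics by virtual classes. Our cluster variables come from the framings used in [CF], obtained from a single Fermi arrow by trialities. The orientation signs are essential (see Example 5.3).

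The plan of writing a mutation as a monomial map followed by a wall-crossing is taken from [DWZ, Na]. For a single gauge group, the interplay of triality and wall-crossing for Witten indices is studied in [QM], and toric examples appear in [BSY]. The chiral cluster seeds of [BBF] also involve vertex operators, but refine ordinary mutation.

As in [FM], we apply triality only at vertices without loops. We prove that distinct objects have distinct cluster variables only for acyclic quivers. We make no claim about the unweighted crystal counts of [CF].

### 1.2 Content of sections and main theorems

In §2, we attach a lattice vertex algebra to a CY4 quiver $Q$. A framing $\tilde Q$ with compact moduli spaces has a partition function $Z_{\tilde Q}$, which records all tautological integrals over their virtual classes.

**Theorem 1.1** (see Theorem 2.6). *If $\tilde Q'$ is obtained from a finite framing $\tilde Q$ by triality at $k$, then $\tilde Q'$ is finite and, after the monomial substitution (2.3),*
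$$Z_{\tilde Q'}=\exp(E'_k)\,Z_{\tilde Q}.$$
*Here $E'_k$ is the residue of the vertex operator of the new simple object at $k$.*

We use these automorphisms to define cluster variables $x_i^t$ for each sequence of trialities $t$. The same sequence determines objects $T_i^t$ of the cluster category $\mathcal C$.

**Theorem 1.2** (see Theorem 2.10). *The variable $x_i^t$ is the partition function of a framing of $Q$ whose moduli spaces are quiver Grassmannians. Up to coefficients, it depends only on the isomorphism class of $T_i^t$ in $\mathcal C$.*

The tools are developed in §3, and both theorems are proved in §4. In §5 we give two applications.

**Theorem 1.3** (see Theorem 5.1). *For a connected acyclic quiver, cluster variables up to coefficients are in bijection with the rigid indecomposable objects of $\mathcal C$. They are finite in number exactly in Dynkin type, where the clusters form the Fomin–Reading complex with parameter $2$.*

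**Theorem 1.4** (see Theorem 5.2). *Take three ADE diagrams with Coxeter numbers $h_1,h_2,h_3$. The explicit automorphism (5.2) of the vertex algebra of the tensor product of their root lattices has order dividing $2(h_1h_2+h_1h_3+h_2h_3)$.*

## Notation

We work over $\mathbb C$ and compose paths like maps. A series $\sum c_p\,p$ of paths is *convergent* if $|c_p|$ grows at most exponentially in the length of $p$. Such a series can be evaluated near any nilpotent representation, because the latter can be conjugated arbitrarily close to $0$.

Powers of $z-w$ are expanded for $|z|>|w|$, and $\operatorname{Res}_z$ is the coefficient of $z^{-1}$. For a power series $y(z)$ and a bundle $\mathcal V$ with Chern roots $w_1,\dots,w_r$, we write $y(\mathcal V)=\prod_p y(w_p)$.

## 2 Triality and cluster variables

In this section, we recall triality, define partition functions and cluster variables, and state the main theorems.

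### 2.1 CY4 quivers and their moves

**Definition 2.1.** A *CY4 quiver* $Q$ is a finite quiver with vertex set $I$ and two kinds of arrows, called *chiral* and *Fermi*. Each Fermi arrow $\lambda:i\to j$ comes with two *relations*: convergent series $\phi_\lambda$ of chiral paths $i\to j$ and $\psi_\lambda$ of chiral paths $j\to i$. They have no constant terms, and
$$\sum_\lambda\psi_\lambda\phi_\lambda=0\quad\text{up to rotation of cycles.}\tag{2.1}$$
We call $Q$ *reduced* if no relation has a linear term. A vertex is *loop-free* if it has no loop of either kind. A *representation* $(V_i)$ is a representation of the chiral arrows, and it is a *solution* if all relations vanish on it.

The relations are the $E$- and $J$-terms of the physics literature. The toric quivers of [CF] are examples.

Let $k$ be loop-free. Collect the chiral arrows at $k$ into matrices
$$a:A\to V_k,\qquad b:V_k\to B,\qquad A=\bigoplus_{j\to k}V_j,\qquad B=\bigoplus_{k\to j}V_j .$$
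The *meson quiver* has the vertices other than $k$, the chiral arrows between them, and one new arrow for each entry of $m=ba$. Every representation has an associated meson representation, and one is nilpotent exactly when the other is.

Suppose that all Fermi arrows at $k$ point to $k$, and put $C=\bigoplus_{\lambda:j\to k}V_j$. Their relations have the form
$$(\phi,\psi)=(au,\;vb),\qquad u:C\to A,\quad v:B\to C,$$
for unique matrices $u,v$ of series in the meson quiver. All other relations are also series in the meson quiver.

**Definition 2.2.** A *move* $Q\to Q'$ is one of the following.

* **(R)** *Reversal.* Reverse a Fermi arrow and exchange its two relations.
* **(C)** *Cancellation.* Suppose that a chiral arrow $x$ occurs as a linear term of $\phi_\lambda$. By the inverse function theorem for convergent series [HK, §3], change the variable $x$ so that $\phi_\lambda=x$. Then set $x=0$ and delete $x$ and $\lambda$.
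* **(T)** *Triality.* Let $Q$ be reduced and $k$ as above, and write $K$ for the new space at $k$. Replace $a,b$ by chiral arrows
$$\iota:K\to A,\qquad c:C\to K,\qquad m:A\to B.$$
Replace the Fermi arrows at $k$ by Fermi arrows
$$K\to B\ \text{ with relations }(m\iota,\;cv),\qquad C\to A\ \text{ with relations }(u-\iota c,\;vm).$$
Keep the other relations, written in terms of $m$.

Move (T) preserves (2.1), because $cv\,m\iota+vm(u-\iota c)$ and $vb\,au$ both rotate to $vmu$. The moves (R) and (C) turn any CY4 quiver into a reduced one.

A *seed* $t$ of a reduced quiver $Q$ is a finite sequence of moves from $Q$ to a reduced quiver $Q^t$.

### 2.2 Orientation signs and the vertex algebra

Let $N=\bigoplus_{i\in I}\mathbb Z\alpha_i$, and put
$$\langle d,e\rangle=\sum_id_ie_i-\sum_{\text{chiral }i\to j}d_ie_j+\sum_{\text{Fermi }i\to j}d_ie_j,\qquad\chi(d,e)=\langle d,e\rangle+\langle e,d\rangle .$$
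The cocycle $(-1)^{\langle d,e\rangle}$ is the quiver version of the signs $\epsilon_{\alpha,\beta}$ of [Bo1, §5].

**Definition 2.3.** Let $\mathbb V_Q=\mathbb Q[y_i^{\pm1},\,y_{i,n}:i\in I,\ n\ge1]$, graded by $\deg y_i=\deg y_{i,n}=\alpha_i$. Put
$$y_i(z)=y_i+\sum_{n\ge1} y_{i,n}z^n,\qquad y^\gamma(z)=\prod_iy_i(z)^{\gamma_i},\qquad e^\gamma=y^\gamma(0).$$
This is the lattice vertex algebra of $(N,\chi)$ [Kac, §5.4]. It is generated by the $e^\gamma$, which act on an element $P$ of degree $d$ by
$$Y(e^\gamma,z)P=(-1)^{\langle\gamma,d\rangle}\,y^\gamma(z)\;P\big|_{\,y_j(w)\mapsto(z-w)^{\chi(\gamma,\alpha_j)}y_j(w)}.\tag{2.2}$$
We set $E_\gamma=\operatorname{Res}_zY(e^\gamma,z)$ and $E_k=E_{\alpha_k}$. For $P,P'$ of degrees $d,d'$, we also write $P\star P'=(-1)^{\langle d,d'\rangle}PP'$.

Each $E_\gamma$ is a derivation of the vertex algebra. If $\chi(\gamma,\gamma)=2$, it preserves conformal weight. Since the weights in degree $d$ are at least $\chi(d,d)/2$, it is then locally nilpotent, and $\exp(E_\gamma)$ is an automorphism.

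**Lemma 2.4.** *Every move gives an identification $\mathbb V_{Q'}=\mathbb V_Q$ respecting $Y$ and $\star$. For the reversal of $\lambda:i\to j$, it is $(-1)^{d_id_j}$ in degree $d$. For (C), it is the identity. For (T), it is*
$$y_k'(z)=y_k(z)^{-1},\qquad y_j'(z)=y_j(z)\,y_k(z)^{a_j}\quad(j\ne k),\tag{2.3}$$
*where $a_j$ is the number of chiral arrows $j\to k$.*

*Proof.* Modulo $2$, reversal changes $\langle\,,\rangle$ by the polarization of $d_id_j$. Cancellation does not change $\langle\,,\rangle$. For (T), write $d_A$ for the dimension of $A$, and so on, so that $d_k'=d_A-d_k$. The form is preserved because
$$(d_k-d_A+d_C)e_k-d_ke_B=(d_k'-d_C)e_k'-d_k'e_A+d_k'e_B-d_Ae_B+d_Ce_A.\qquad\square$$

### 2.3 Framings and DT4 partition functions

A *framing* of $Q$ is a CY4 quiver $\tilde Q$ with one more vertex $\infty$, whose deletion gives back $Q$. For $d\in\mathbb N^I$, let $Y_d$ be the moduli space of *cyclic* representations of dimension $d+\alpha_\infty$, that is, those generated by $V_\infty=\mathbb C$. It is smooth and projective over the affine quotient, so its nilpotent locus is compact. It carries tautological bundles $\mathcal V_i$.

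Near the nilpotent locus, the relations give sections $\phi$ of $F=\bigoplus_{\lambda:i\to j}\mathcal Hom(\mathcal V_i,\mathcal V_j)$ and $\psi$ of $F^\vee$. By (2.1), $\psi(\phi)=0$. Choose Hermitian metrics and put
$$\sigma=\phi+\psi^*.$$
At a zero of $\sigma$ we have $0=\psi(\phi)=-|\psi|^2$, so the zeros of $\sigma$ are the solutions. Let $M_d$ be the set of nilpotent solutions.

**Definition 2.5.** The framing is *finite* if each $M_d$ is open in the set of solutions and almost all $M_d$ are empty. In this case $[M_d]^{\rm vir}\in H_*(M_d,\mathbb Z)$ is the Euler class of $F$ localized by $\sigma$, for the complex orientations of $Y_d$ and $F$. The *partition function* is
$$Z_{\tilde Q}=y_\infty\sum_d\int_{[M_d]^{\rm vir}}\prod_{i\in I}y_i(\mathcal V_i)\ \in\ \mathbb V_{\tilde Q}.$$

This class is independent of the metrics, since these form a convex set. It is the construction of [BJ] in a single chart, and the topological counterpart of the class of [OT]. We use nothing beyond the definition.

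**Theorem 2.6.** *Let $\tilde Q\to\tilde Q'$ be a move other than triality at $\infty$. Then $\tilde Q$ is finite if and only if $\tilde Q'$ is. In that case, under the identification of Lemma 2.4,*
$$Z_{\tilde Q'}=Z_{\tilde Q}\quad\text{for (R) and (C)},\qquad Z_{\tilde Q'}=\exp(E_k')\,Z_{\tilde Q}\quad\text{for (T) at }k,$$
*where $E_k'=\operatorname{Res}_zY(y_k',z)$.*

**Example 2.7.** Let $\tilde Q$ consist of two chiral arrows $\infty\to k$. The moduli spaces are a point, $\mathbb P^1$ and a point, so $Z_{\tilde Q}=y_\infty(1+y_{k,1}+y_k^2)$. Triality reverses both arrows, so $Z_{\tilde Q'}=y'_\infty$. Formula (2.2) gives $\exp(-E'_k)y'_\infty=y'_\infty(1-y'_{k,1}+y_k'^2)$, which equals $Z_{\tilde Q}$ by (2.3).

### 2.4 Cluster variables and the cluster category

Fix a reduced quiver $Q$. Choose a lattice $L$ containing $N$ as a direct summand, and an extension of $\langle\,,\rangle$ to $L$ for which $\chi:L\to N^*$ is surjective. One can always take $L=N\oplus N^*$ with $\langle d+f,d'+f'\rangle=\langle d,d'\rangle+f(d')$.

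Let $\mathbb V\supset\mathbb V_Q$ be the vertex algebra of $L$. The elements $\pm e^\kappa$ with $\chi(\kappa,N)=0$ are the *coefficients*. We write $P\doteq P'$ if $P=\pm P'\star e^\kappa$ for such a $\kappa$. By (2.2), the operators $E_\gamma$ with $\gamma\in N$ commute with $-\star e^\kappa$. If $\chi$ is unimodular on $N$, we may take $L=N$, and the only coefficients are signs.

**Definition 2.8.** For a seed $t$, identify all intermediate vertex algebras with $\mathbb V_Q$ by Lemma 2.4. The generators of $\mathbb V_{Q^t}$ become $y_i^t=\pm e^{\alpha_i^t}$ for a basis $(\alpha_i^t)$ of $N$. Let $\Phi_t\in\operatorname{Aut}(\mathbb V)$ be the composition of the operators $\exp(E_k')$ of the trialities in $t$. Choose $\omega_i^t\in L$ with $\chi(\omega_i^t,\alpha_j^t)=\delta_{ij}$. The *cluster variables* of $t$ are
$$x_i^t=\Phi_t^{-1}\big(e^{\omega_i^t}\big)\in\mathbb V .$$
They are defined up to coefficients and form the *cluster* of $t$. The *cluster algebra* is the vertex subalgebra generated by all cluster variables and coefficients. We omit $t$ for the empty sequence.

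**Example 2.9** (Exchange relations). Let $k$ be loop-free. Let $a_j$ and $b_j$ count the chiral arrows $j\to k$ and $k\to j$, and let $c_j$ count the Fermi arrows between $j$ and $k$. Triality at $k$ sends $(a_j,b_j,c_j)$ to $(c_j,a_j,b_j)$.

By (2.2), $E_\gamma e^\lambda$ vanishes if $\chi(\gamma,\lambda)\ge0$ and equals $\pm e^{\lambda+\gamma}$ if $\chi(\gamma,\lambda)=-1$. So repeated triality at $k$ fixes $x_j$ for $j\ne k$, and it produces
$$x_k'=e^{\omega'},\qquad x_k''=e^{\omega''}\pm e^{\omega''-\alpha_k},\qquad\text{where}\quad\omega'=-\omega_k+\sum a_j\omega_j,\quad\omega''=-\omega'+\sum c_j\omega_j .$$
For suitable coefficients $p,p'$ this reads
$$x_kx_k'=\prod x_j^{a_j},\qquad x_k''\prod x_j^{a_j}=p\,x_k\prod x_j^{c_j}+p'\,x_k'\prod x_j^{b_j}.$$
A third triality returns $x_k$, because $\exp(E_{-\alpha_k})\exp(E_{\alpha_k})\exp(E_{-\alpha_k})$ lifts the reflection in $\alpha_k$.

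We now recall the categories. The completed Ginzburg dg algebra $\Gamma$ of a CY4 quiver is generated by

* the chiral arrows $x$ in degree $0$, and opposite arrows $x^*$ in degree $-2$;
* the Fermi arrows $\lambda$ and opposite arrows $\bar\lambda$, both in degree $-1$;
* one loop $\eta_i^*$ of degree $-3$ at each vertex.

Its potential is $W=\sum_\lambda(\bar\lambda\phi_\lambda+\lambda\psi_\lambda)$, so that $d\lambda=\phi_\lambda$ and $d\bar\lambda=\psi_\lambda$. Let $\mathcal D=\mathcal D_Q$ be the triangulated category generated by the vertex simples $S_i$, and let $T_i$ be the indecomposable summands of $\Gamma$. We use two standard facts ([VdB]; see also [KY, Appendix]).

* **(F1)** The category $\mathcal D$ lies in $\operatorname{per}\Gamma$, and its standard heart consists of the nilpotent solutions. For $G\in\mathcal D$ and $X\in\operatorname{per}\Gamma$, we have $\operatorname{Hom}(G,X)\cong\operatorname{Hom}(X,G[4])^*$.
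* **(F2)** (Koszul duality.) The category $\mathcal D$ consists of the twisted complexes over a cyclic $A_\infty$-category $\mathsf A_Q$ with objects $S_i$. Apart from identities, its morphisms of degree $p$ are dual to the generators of $\Gamma$ of degree $1-p$. The functor $X\mapsto\operatorname{RHom}(X,-)$ is an anti-equivalence from $\operatorname{per}\Gamma$ to $\mathsf A_Q$-modules with finite-dimensional cohomology.

The *cluster category* is $\mathcal C=\operatorname{per}\Gamma/\mathcal D$. It is 3-Calabi–Yau when $H^0\Gamma$ is finite-dimensional [Gu], which we do not assume.

By Lemma 3.4, a seed $t$ identifies $\mathcal D_{Q^t}$ with $\mathcal D$. By (F2), it also identifies the perfect categories. Let $S_i^t$ and $T_i^t$ be the images of the simples and projectives of $Q^t$. The object $T_i^t$ is characterized by $\operatorname{RHom}(T_i^t,S_j^t)=\delta_{ij}\mathbb C$.

A finite framing $\tilde Q$ of $Q$, or of any quiver obtained from $Q$ by moves, gives an object and a vector.

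* The object $X(\tilde Q)\in\operatorname{per}\Gamma$ is defined by $\operatorname{RHom}(X(\tilde Q),-)=\operatorname{RHom}(S_\infty,-)[2]$ on $\mathcal D$.
* Write $Z_{\tilde Q}=P\star y_\infty$ with $P\in\mathbb V_Q$, and choose $g\in L$ with $\chi(g,-)=\chi(\alpha_\infty,-)$ on $N$. The vector $\theta(\tilde Q)=P\star e^g\in\mathbb V$ is defined up to coefficients.

**Theorem 2.10.** *Let $Q$ be a reduced CY4 quiver, and let $s,t$ be seeds.*

1. *There is a finite framing $\tilde Q$ of $Q$ with $X(\tilde Q)\cong T_i^t$ in $\mathcal C$ and $x_i^t\doteq\theta(\tilde Q)$. Its moduli space $M_d$ is the set of quotients of the module $H^1X(\tilde Q)$ of dimension $d$.*
2. *For any finite framing $\tilde Q$ of $Q$ with $X(\tilde Q)\cong T_i^t$ in $\mathcal C$, there is an integer $n$ with $\theta(\tilde Q)\doteq n\,x_i^t$.*
3. *If $T_i^t\cong T_j^s$ in $\mathcal C$, then $x_i^t\doteq x_j^s$.*
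4. *If $T_i^t\cong T_i$ in $\mathcal C$ for all $i$, then $\Phi_t(e^\gamma)=\pm e^{w\gamma}$ for all $\gamma\in N$, where $w$ is the linear map with $w\alpha_i=\alpha_i^t$.*

## 3 Background and tools

In this section, we compare charts across a triality, cross one wall, and describe the effect of the moves on categories.

### 3.1 Removing transverse equations

**Lemma 3.1.** *Let $F=F_0\oplus F_1$ be a sum of Hermitian bundles on an oriented manifold $Y$. Let $\phi,\psi$ be smooth sections of $F,F^\vee$ with $\psi(\phi)=0$. Suppose that $\phi_1$ is transverse, with oriented zero locus $Y_0$. Then $(\phi,\psi)$ and $(\phi_0,\psi_0)|_{Y_0}$ have the same zeros. They define the same virtual class on any compact open set of zeros.*

*Proof.* Differentiate $\psi(\phi)=0$ at a point where $\phi=0$ and $\psi_0=0$. This gives $\psi_1\circ d\phi_1=0$, so $\psi_1=0$, and the zeros agree.

For $0\le s\le1$, put $\sigma_s=(\phi_0+\psi_0^*,\ \phi_1+s\psi_1^*)$. At a zero of $\sigma_s$ we have $0=\psi(\phi)=-|\psi_0|^2-s|\psi_1|^2$. Hence the zero set is independent of $s$, and so is the localized Euler class. For $s=0$ it is the class of $\phi_0+\psi_0^*$ on $Y_0$. $\square$

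Let $k\ne\infty$ be a loop-free vertex of a framing. A representation is cyclic exactly when its meson representation is cyclic and $a$ is surjective. We now write $Y_d^+,M_d^+,Z^+$ for $Y_d,M_d,Z$. Requiring instead that the meson representation is cyclic and $b$ is injective gives smooth spaces $Y_d^-$. We define $M_d^-$, finiteness of $M^-$, and $Z^-$ as before.

**Proposition 3.2.** *Let $\tilde Q\to\tilde Q'$ be triality at $k\neq\infty$. Then $M^+(\tilde Q)$ is finite if and only if $M^-(\tilde Q')$ is, and in that case $Z^+_{\tilde Q}=Z^-_{\tilde Q'}$.*

*Proof.* On a solution of $\tilde Q'$, the new meson $\iota c$ equals $u$. This is a series without constant term in the meson quiver of $\tilde Q$. So cyclicity and nilpotence of the new meson representation can be tested in that quiver. In particular, $M^-(\tilde Q')$ lies in the open subset $Y\subset Y^-(\tilde Q')$ which parametrizes

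* a cyclic representation of the meson quiver of $\tilde Q$;
* a subspace $K\subset A$;
* a map $c:C\to K$.

Split $A=K\oplus K^\perp$, and apply Lemma 3.1 with
$$F_1=\mathcal Hom(K,B)\oplus\mathcal Hom(C,K),\qquad\phi_1=\big(m|_K,\ \operatorname{pr}_Ku-c\big).$$
Varying $m$ and $c$ shows that $\phi_1$ is transverse. Its second component determines $c$. Its first says that $m=ba$, where $a$ is the projection to $V_k=A/K$. Thus $Y_0$ is a neighbourhood of the nilpotent locus in $Y^+(\tilde Q)$. It has the complex orientation, because the first component is holomorphic and the second has derivative $-1$ in $c$.

On $Y_0$, the Fermi arrows $C\to A$ contribute the bundle $\mathcal Hom(C,V_k)$ to $F_0$, with relations $(au,vb)$. The other relations are unchanged. So the solutions and the virtual classes agree. Finally, $y_k(\mathcal V_k)=y_k(A)\,y_k(K)^{-1}$, which is the substitution (2.3). $\square$

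### 3.2 Wall-crossing at a loop-free vertex

The next formula is of the kind proved in [Bo2, BKLT]. We prove it directly, because our relations converge only locally and we need the exact signs.

**Proposition 3.3.** *Let $k\ne\infty$ be a loop-free vertex of any framing. Then $M^+$ is finite if and only if $M^-$ is, and in that case $Z^+=\exp(E_k)Z^-$.*

*Proof.* Fix $d_j$ for $j\ne k$ and let $r=d_k$ vary. We proceed in four steps.

*1. Compactness.* Let $\mathcal B$ be a small neighbourhood of the nilpotent locus in the moduli space of cyclic meson representations. Let $\mathcal R_r$ consist of a point of $\mathcal B$ together with maps $a:A\to\mathbb C^r$ and $b:\mathbb C^r\to B$ such that $ba=m$. This is a complex manifold, being a free quotient of an open set of representations.

The spaces $Y_r^\pm$ over $\mathcal B$ are $GL_r$-quotients of open subsets of $\mathcal R_r$. They are closed in Grassmann bundles of $A$ and of $B$. So they are proper over $\mathcal B$, and empty for large $r$.

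A solution remains a solution, with the same mesons, when $\mathbb C^r$ is replaced by $\operatorname{im}a$ or by $\mathbb C^r/\ker b$. Hence the solutions in $\bigsqcup_rY_r^+$, in $\bigsqcup_rY_r^-$ and in $\bigsqcup_r\mathcal R_r$ have the same image $\mathcal Z\subset\mathcal B$. By properness, either finiteness condition says that $\mathcal Z$ lies in the nilpotent locus after shrinking $\mathcal B$, and that it is then empty for almost all $(d_j)_{j\ne k}$. This proves the first claim. From now on $\mathcal Z$ is compact.

*2. Abelian integrals.* Choose metrics on the tautological bundles of $\mathcal B$, and put $\mu=aa^*-b^*b$ on $\mathcal R_r$. Since
$$|\mu|^2=|aa^*|^2+|b^*b|^2-2|m|^2,$$
the map $\mu$ is proper over $\mathcal Z$.

Write $\mathbb C^r=\bigoplus\mathcal L_p$, and let $z_p$ be the $U(1)^r$-equivariant class $c_1(\mathcal L_p)$. The entries of $\mu$ below the diagonal form an equivariant section $\mu_>$ of $\bigoplus_{p>q}\mathcal Hom(\mathcal L_q,\mathcal L_p)$. Let $\Xi_r$ be the pullback of the equivariant Thom class by $(\sigma,\mu_>)$, multiplied by $\prod_{p<q}(z_p-z_q)$.

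For $l+n=r$, put
$$X_{l,n}=\{\mu_{pp}=1\text{ for }p\le l,\ \ \mu_{pp}=-1\text{ for }p>l\}\,/\,U(1)^r .$$
This is the complex manifold $\{a_p\ne0\text{ for }p\le l,\ b_p\ne0\text{ for }p>l\}/(\mathbb C^*)^r$, and $\Xi_r$ has compact support on it. Let $f$ be a polynomial in the $z_p$ and the Chern classes of the other $\mathcal V_j$, symmetric in the $z_p$. Define
$$I_{l,n}(f)=\int_{X_{l,n}}\Xi_r\,f .$$

*3. The two ends.* In $X_{r,0}$ and $X_{0,r}$, the section $\mu_>$ cuts out transversely the full flag bundle $\{\mu=\pm1\}/U(1)^r$ over $Y_r^\pm$. The factor $\prod_{p<q}(z_p-z_q)$ is the Euler class of its vertical tangent bundle, so it integrates to $r!$ on the fibres. This is Martin's abelianization [Ma], and it gives
$$I_{r,0}(f)=r!\int_{[M_r^+]^{\rm vir}}f,\qquad I_{0,r}(f)=r!\int_{[M_r^-]^{\rm vir}}f.\tag{3.1}$$

*4. One sign at a time.* Reduce by all circles except the $l$-th, and let $\mu_{ll}$ run from $-1$ to $1$. The class $\Xi_r$ has compact support on this cobordism. The fixed locus of the $l$-th circle is $\{a_l=b_l=0\}=X_{l-1,n}$, with normal bundle $\mathcal N=\mathcal Hom(A,\mathcal L_l)\oplus\mathcal Hom(\mathcal L_l,B)$. Localization on a manifold with boundary [Kal] gives
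$$I_{l,n}(f)-I_{l-1,n+1}(f)=\operatorname{Res}_{z_l}\int_{X_{l-1,n}}\frac{\Xi_r\,f}{e(\mathcal N)}.$$
The sign is fixed by the weight one action on $\mathbb C$, whose two quotients are a point and the empty set.

All components of $\sigma$ and $\mu_>$ involving $\mathcal L_l$ vanish on the fixed locus. So $\Xi_r$ restricts to the product of $\Xi_{r-1}$, the Euler class of the Fermi summands involving $\mathcal L_l$, and $\prod_{q\ne l}(z_l-z_q)(z_q-z_l)$. Therefore $\Xi_r/e(\mathcal N)=\Xi_{r-1}\,\zeta(z_l)$, where
$$\zeta(z)=\prod_{j\in I\cup\{\infty\}}\ \prod_{w}\ (z-w)^{\langle\alpha_j,\alpha_k\rangle}(w-z)^{\langle\alpha_k,\alpha_j\rangle}$$
and $w$ runs over the Chern roots of $\mathcal V_j$ on $X_{l-1,n}$.

Put $Df=\operatorname{Res}_z\zeta(z)f(z,\dots)$, which is symmetric in the remaining roots. We have shown that $I_{l,n}=I_{l-1,n+1}+I_{l-1,n}\circ D$. By induction, $I_{r,0}=\sum_i\binom riI_{0,r-i}\circ D^i$. With (3.1) this becomes
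$$\int_{[M_r^+]^{\rm vir}}f=\sum_i\frac1{i!}\int_{[M^-_{r-i}]^{\rm vir}}D^if .$$
Take $f$ to be $f_r=y_\infty\prod_jy_j(\mathcal V_j)$ with $\operatorname{rk}\mathcal V_k=r$. Comparing $\zeta$ with (2.2) gives $Df_r=E_kf_{r-1}$. Since $D$ acts on Chern roots and $E_k$ on the variables $y$, we get $D^if_r=E_k^if_{r-i}$. Summing over all dimensions finishes the proof. $\square$

### 3.3 Triality as a tilt

For finite potentials, the statement on (T) below is due to Oppermann [Op]. We include an argument that applies to series.

**Lemma 3.4.** *Every move induces an $A_\infty$-equivalence $\mathcal D_{Q'}\simeq\mathcal D_Q$. For (R) and (C), it preserves the simples. For (T), it sends $S_k'$ to $S_k[1]$, and $S_j'$ to the universal extension*
$$0\to S_k^{a_j}\to S_j'\to S_j\to0 .$$
*The equivalence for a framing restricts to the one for the unframed quiver.*

*Proof.* Move (R) only renames generators. Let $\eta_i$ be the coordinate dual to the identity of $S_i$. Suppressing Koszul signs, the full potential of $\mathsf A_Q$ is
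$$\mathbf W=W+\operatorname{tr}\,\eta\Big(\sum[x,x^*]+\sum[\lambda,\bar\lambda]\Big)+\operatorname{tr}\,\eta^*\eta^2,$$
and $d=\{\mathbf W,-\}$.

We use the following reduction in a cyclic $A_\infty$-category $\mathsf B$. Let $\xi$ be a set of coordinates of one degree, and suppose that modulo $\xi$ the functions $d\xi$ are linear functions $\xi'$. Suppose that $\xi,\xi'$ are linearly independent and Poisson commute. Then $\mathsf B_0=\{\xi=\xi'=0\}$ is a subcategory with $\mathsf B/\mathsf B_0$ acyclic. Its orthogonal $\mathsf B_0^\perp\subset\mathsf B_0$ is acyclic by duality, and it is an ideal by cyclicity. So $\mathsf B$ is quasi-isomorphic to $\mathsf B_0/\mathsf B_0^\perp$, whose potential is obtained by restriction.

For (C), the change of variables extends to a symplectic change of $(x,x^*)$. We then take $\xi=\lambda$ and $\xi'=x$.

For (T), let $\mathsf B$ be the full subcategory of twisted complexes on $S_k[1]$ and the $S_j'$. Its potential is obtained by putting $V_k=A\oplus K[1]$ and expanding $\mathbf W$ around $a=\binom10$. This point is a solution because $u$ has no constant term. Take $\xi=a-\binom10$. Since $da=\eta_ka-a\eta_A$, on $\mathsf B_0$ we have
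$$\eta_k=\begin{pmatrix}\eta_A&\iota\\0&\eta_K\end{pmatrix},\quad b=(m,\ \beta),\quad b^*=\binom{m^*}{\bar\beta},\quad\lambda_C=\binom\rho c,\quad\bar\lambda_C=(\bar\rho,\ c^*).$$
Here $\lambda_C$ collects the Fermi arrows at $k$. The entries $\iota,m,c$ have degree $0$, and $\beta,\bar\beta,\rho,\bar\rho$ have degree $-1$. So the surviving coordinates are those of $\mathsf A_{Q'}$. Apart from the terms containing $\eta$, which are fixed by unitality, the restricted potential is
$$W_{\rm other}+\bar\rho\,(u\pm\iota c)+\rho\,vm\pm\bar\beta\,m\iota\pm\beta\,cv .$$
Changing the signs of $\iota$ and $c$ makes the first two signs those of Definition 2.2. The last one is then forced by (2.1), unless $v=0$ or $A=0$. In the first case the term is absent, and in the second we may still change the sign of $c$. This gives the potential of $Q'$.

All these constructions commute with omitting the vertex $\infty$. $\square$

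Let $\mathcal F\subset\operatorname{per}\Gamma$ consist of the objects whose minimal resolution involves only $T_j[-1]$, $T_j$ and $T_j[1]$. The following argument is that of Amiot [Am] and Guo [Gu].

**Lemma 3.5.** *The functor $\mathcal F\to\mathcal C$ is fully faithful.*

*Proof.* Let $X,X'\in\mathcal F$ and $G\in\mathcal D$. Any map $X\to G$ factors through $G'=\tau_{\le1}G$. By (F1), $\operatorname{Hom}(G',X'[p])$ is dual to $\operatorname{Hom}(X',G'[4-p])$. This vanishes for $p\le1$, because $G'[4-p]$ then lies in degrees at most $-2$. So every composition $X\to G\to X'[p]$ with $p\in\{0,1\}$ is zero. The case $p=0$ gives faithfulness, and the case $p=1$ gives fullness. $\square$

## 4 Proofs of Theorems 2.6 and 2.10

We first assemble the triality formula. We then carry framings along seeds in both directions, and evaluate them in a seed where their only moduli space is a point.

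### 4.1 Proof of Theorem 2.6

Reversing $\lambda:i\to j$ replaces one component of $\sigma$ by its adjoint. This changes the orientation of $F$ by $(-1)^{d_id_j}$, which is the sign in Lemma 2.4.

For (C), the change of variables is an isomorphism near the nilpotent locus which preserves cyclicity and the tautological bundles. Lemma 3.1 then applies with $\phi_1=x$.

For (T), Propositions 3.2 and 3.3 give the statement on finiteness, together with
$$Z^+_{\tilde Q'}=\exp(E_k')Z^-_{\tilde Q'}=\exp(E_k')Z^+_{\tilde Q}.\qquad\square$$

### 4.2 Transporting framings

**Proposition 4.1.** *Let $Q_1\to Q_2$ be one of the moves in a seed. Put $\Phi=\exp(E_k')$ if it is a triality, and $\Phi=1$ otherwise. For every finite framing of either quiver, there is a finite framing of the other such that*
$$\theta(\tilde Q_2)\doteq\Phi\,\theta(\tilde Q_1).$$
*If one of $X(\tilde Q_1),X(\tilde Q_2)$ is isomorphic in $\mathcal C$ to a shift of some $T_i^t$, then the two are isomorphic in $\mathcal C$.*

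*Proof.* By (2.2), the map $P\star y_\infty\mapsto P\star e^g$ commutes with $E_\gamma$ for $\gamma\in N$. A move replaces $y_\infty$ by $\pm e^\gamma\star y_\infty$ for some $\gamma\in N$, and $g$ may then be replaced by $g+\gamma$. So Theorem 2.6 gives the formula for $\theta$ whenever two framings are related by a move. By Lemma 3.4, a move changes $S_\infty$, and hence $X$, only by an object of $\mathcal D$. It remains to lift the given move to framings.

Moves (R) and (C) on arrows incident to $\infty$ do not change the unframed quiver. So we may assume that the relations of such Fermi arrows have no linear terms, and we may orient these arrows as we wish. A framing of $Q_1$ then admits the given move, and the result is a framing of $Q_2$.

Conversely, let $\tilde Q_2$ be given. Move (R) is its own inverse.

*Cancellation.* We may assume that $\phi_\lambda=x$ in $Q_1$. Add to $Q_1$ the arrows of $\tilde Q_2$ at $\infty$, and all terms of its relations which meet $\infty$. The left side of (2.1) now vanishes on setting $x=0$, and also on deleting $\infty$. So up to rotation it is $\psi'x$, for a convergent series $\psi'$ of paths through $\infty$. Subtracting $\psi'$ from $\psi_\lambda$ gives a framing of $Q_1$ which cancels to $\tilde Q_2$.

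*Triality.* We use the move opposite to (T). It starts from Fermi arrows pointing away from $k$, with relations $(vb,au)$. It introduces chiral arrows $p:B\to K$, $c:K\to C$, $m:A\to B$, and Fermi arrows with relations $(pm,uc)$ and $(v-cp,mu)$.

The proofs of Proposition 3.2 and Lemma 3.4 used reducedness only to know that $u$ has no constant term. They apply to the opposite move whenever $v$ has none. In the first proof, one takes $V_k=\ker p$ and $\phi_1=\big(pm,(v-cp)|_{V_k^\perp}\big)$. The conclusion is that $Z^+$ of the new quiver is $Z^-$ of the old one.

Apply the opposite move to $Q_2$. It gives chiral arrows $p:A\to V_k$, $q:V_k\to B$, and a meson $n:C\to A$. The relations created by the two moves are
$$(pn,\ vq),\qquad(m-qp,\ nv),\qquad(u-n,\ vm).$$
Cancelling $m$ and $n$ leaves $(pu,vq)$ with $m=qp$. This is $Q_1$, and the two monomial substitutions are inverse to each other. The same steps applied to $\tilde Q_2$ give a framing $\tilde Q_1$ of $Q_1$. By Proposition 3.3 it is finite, and
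$$Z^+_{\tilde Q_1}=Z^-_{\tilde Q_2}=\exp(-E_k')Z^+_{\tilde Q_2}.$$

The two tilts are also inverse to each other. So the two objects $X$ agree in $\mathcal C$, up to an autoequivalence fixing the simples of $Q_1$. Such an autoequivalence fixes every $S_j^t$, since these are obtained by shifts and universal extensions and coextensions. It therefore fixes every $T_i^t$. $\square$

### 4.3 Proof of Theorem 2.10

We begin with two observations on the object $X$ of a framing. First, $X$ lies in the subcategory $\mathcal F$ of the quiver being framed, because $\operatorname{Ext}^p(S_\infty,S_j)=0$ unless $1\le p\le3$. Second, for a nilpotent solution $G$ of the unframed quiver,
$$\operatorname{Ext}^1(S_\infty,G)=\operatorname{Hom}(X[1],G)=\operatorname{Hom}(H^1X,G).$$
A point of $M_d$ is an extension of $S_\infty$ by such a $G$. An extension is cyclic exactly when the corresponding map $H^1X\to G$ is surjective. This is the description of $M_d$ in (1).

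For $\varepsilon\in\{0,1\}$, put $x^t_{i,\varepsilon}=\Phi_t^{-1}\big(e^{(-1)^\varepsilon\omega_i^t}\big)$. We prove (1)–(3) for $x^t_{i,\varepsilon}$ and $T_i^t[\varepsilon]$.

(1) If $\varepsilon=0$, frame $Q^t$ by one Fermi arrow $\infty\to i$ with zero relations. If $\varepsilon=1$, frame it by one chiral arrow $i\to\infty$. This framing is finite, with $Z=y_\infty$. So $\theta\doteq e^{(-1)^\varepsilon\omega_i^t}$ and $X=T_i^t[\varepsilon]$. Transport it back to $Q$ by Proposition 4.1.

(2) Transport the given framing to $Q^t$. By Lemma 3.5 for $Q^t$, its object is isomorphic to $T_i^t[\varepsilon]$ already in the perfect category. Hence
$$\operatorname{Ext}^1(S_\infty,S_j^t)=0,\qquad\chi(\alpha_\infty,\alpha_j^t)=(-1)^\varepsilon\delta_{ij}.$$
So $M_d$ is empty for $d\ne0$, and $M_0$ is a point. The transported vector $\Phi_t\theta(\tilde Q)$ is therefore $n\,e^{(-1)^\varepsilon\omega_i^t}$ up to coefficients, where $n=\deg[M_0]^{\rm vir}\in\mathbb Z$.

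(3) By (1) and (2), each of the two variables is an integer multiple of the other, up to coefficients. By (1), both are non-zero polynomials over $\mathbb Z$. So the integers are $\pm1$.

(4) Consider the set of $\lambda\in L$ for which $\Phi_t(e^\lambda)=\pm e^{w\lambda}$ for some $w\lambda\in L$. It contains every $\kappa$ with $\chi(\kappa,N)=0$, and by (3) it contains $\pm\omega_i$. Since
$$Y(e^\lambda,z)e^{\lambda'}=\pm z^{\chi(\lambda,\lambda')}\big(e^{\lambda+\lambda'}+O(z)\big),$$
it is closed under addition, and $w$ is an additive isometry on it. So this set is all of $L$.

The operator $\Phi_t$ shifts degrees by elements of $N$, so $w\alpha_i\in N$. Moreover, $\chi(w\alpha_i,\omega_j^t)=\chi(w\alpha_i,w\omega_j)=\delta_{ij}$. Hence $w\alpha_i=\alpha_i^t$. $\square$

## 5 Acyclic quivers and triples of Dynkin diagrams

In this final section, we apply Theorem 2.10 in two cases where the cluster category is well understood.

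### 5.1 Acyclic quivers

Let $Q$ be connected and acyclic, without Fermi arrows. Call $X\in\mathcal C$ *rigid* if $\operatorname{Ext}^1(X,X)=\operatorname{Ext}^2(X,X)=0$. We recall the following results.

* Induction along $\mathbb CQ\to\Gamma$ identifies $\mathcal C$ with $D^b(\mathbb CQ)/\tau^{-1}[2]$ [Gu].
* The rigid indecomposables are the objects $R[-1]$, $R$ and $T_i[1]$, where $R$ runs over the exceptional $\mathbb CQ$-modules. Each is a summand of a cluster-tilting object [Zh, ZZ].
* The simples of all hearts reached by simple tilts are spherical, and tilting induces mutation of cluster-tilting objects. Mutation has order three and is transitive [KQ, ZZ].

So all vertices of all seeds are loop-free, and the objects $\bigoplus_iT_i^t$ are exactly the cluster-tilting objects. By Theorem 2.10(3), each rigid indecomposable $X$ has a cluster variable $x_X$. Using the representatives listed above, choose $g(X)\in L$ with $\chi(g(X),\alpha_j)=\langle[X],\alpha_j\rangle$. Write $\operatorname{Gr}^d(R)$ for the variety of quotients of $R$ of dimension $d$.

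**Theorem 5.1.** *If $X=R$ or $X=T_i[1]$, then $x_X\doteq e^{g(X)}$. If $X=R[-1]$, then*
$$x_X\doteq\Big(\sum_d\int_{\operatorname{Gr}^d(R)}\prod_iy_i(\mathcal V_i)\Big)\star e^{g(X)}.\tag{5.1}$$
*The map $X\mapsto x_X$ is a bijection onto the cluster variables up to coefficients, and it matches cluster-tilting objects with clusters. These sets are finite exactly when $Q$ is Dynkin. In that case the clusters are the facets of the Fomin–Reading complex with parameter $2$.*

*Proof.* Let $f:P^{-1}\to P^0$ be a minimal projective presentation of $R$.

For $X=R[-1]$, add a chiral arrow $\infty\to j$ for each summand $P_j$ of $P^0$, and a Fermi arrow $\infty\to j$ for each summand $P_j$ of $P^{-1}$. Let $\phi$ be given by $f$, and let $\psi=0$. This framing is finite because its chiral quiver is acyclic. Its object is $R[-1]$, and $M_d=\operatorname{Gr}^d(R)$. At a quotient $R/R'$, the cokernel of $d\phi$ is $\operatorname{Ext}^1_{\mathbb CQ}(R',R/R')$. This is a quotient of $\operatorname{Ext}^1_{\mathbb CQ}(R,R)=0$. So the virtual class is the fundamental class, and $\theta$ is the right side of (5.1).

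For $X=R$, use Fermi arrows $\infty\to j$ for $P^0$ and chiral arrows $j\to\infty$ for $P^{-1}$. Let $\phi=0$, and let $\psi$ be given by $f$. The object is $R$, and $\theta=e^{g(X)}$. For $X=T_i[1]$, use one chiral arrow $i\to\infty$.

In each case some monomial occurs in $\theta$ with multiplicity $\pm1$. Since $x_X$ is a polynomial over $\mathbb Z$, the integer in Theorem 2.10(2) is $\pm1$. This proves the formulae.

The expression (5.1) is not homogeneous, because $d=0$ and $d=\underline{\dim}\,R$ both contribute. Its lowest degree is $g(X)$. So $x_X$ determines whether $X$ has the form $R[-1]$, and in all cases it determines $[X]$. Exceptional modules are determined by their dimension vectors, so $X\mapsto x_X$ is injective.

The finiteness statement follows because there are finitely many exceptional modules exactly in Dynkin type. In that case the cluster-tilting objects form the Fomin–Reading complex by [Th, Zh]. $\square$

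### 5.2 Periodicity for triples

Let $\Delta_1,\Delta_2,\Delta_3$ be ADE quivers with Coxeter numbers $h_1,h_2,h_3$, and put $\Lambda=\mathbb C\Delta_1\otimes\mathbb C\Delta_2\otimes\mathbb C\Delta_3$. The lattice $N=K_0(\Lambda)$ is the tensor product of the three root lattices. Its Euler form $\langle\,,\rangle_\Lambda$ is the product of the three Euler forms. Let $\mathbb V_\Lambda$ be the vertex algebra of Definition 2.3 for this form.

Number the vertices $1,\dots,n$ of $\Delta_1$ so that arrows decrease the number. With $s_p$ the simple reflections, put
$$\beta_p=s_1\cdots s_{p-1}(\alpha_p),\qquad\mathsf c=s_1\cdots s_n .$$
The map $\mathsf c\otimes1\otimes1$ preserves $\langle\,,\rangle_\Lambda$. We denote it again by $\mathsf c$, and let it act on $\mathbb V_\Lambda$ by $y^\gamma(z)\mapsto y^{\mathsf c\gamma}(z)$.

Number the simple modules $N_1,\dots,N_r$ of $\mathbb C\Delta_2\otimes\mathbb C\Delta_3$ so that arrows increase the number, and let $\nu_q=[N_q]$. Define
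$$\mathsf Z=\mathsf c^{-1}U,\qquad U=\prod_{p,q}\exp\big(E_{-\beta_p\otimes\nu_q}\big),\tag{5.2}$$
where the factors are applied in the lexicographic order of $(p,q)$, starting with $(1,1)$.

**Theorem 5.2.** *Let $\ell=h_1h_2+h_1h_3+h_2h_3$. Then $\mathsf Z^\ell(e^\gamma)=\pm e^\gamma$ for all $\gamma\in N$. In particular, $\mathsf Z^{2\ell}=1$.*

*Proof.* We follow Keller's strategy for pairs [Ke2], in four steps.

*1. The quiver.* The minimal resolution of $\Lambda$ has a generator of degree $1-p$ for each $p$-cell of $\Delta_1\times\Delta_2\times\Delta_3$, where $p=1,2,3$. By [Ke1], the 4-Calabi–Yau completion of $\Lambda$ is therefore the Ginzburg algebra of a reduced CY4 quiver $Q$. This has a chiral arrow for each edge, a Fermi arrow for each square, and a backward chiral arrow for each cube. The forms $\langle\,,\rangle$ and $\langle\,,\rangle_\Lambda$ have the same symmetrization. So we can identify $\mathbb V_Q$ with $\mathbb V_\Lambda$ by a sign in each degree, respecting $Y$ and $\star$ and fixing the generators $y_v$.

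Let $\tau_1,\tau_2,\tau_3$ be the Auslander–Reiten translations of the three factors. The completion is the tensor algebra of the bimodule inducing $(\tau_1\tau_2\tau_3)^{-1}$. So for $G\in D^b(\Lambda)$, viewed also as an object of $\mathcal D$, there is a triangle
$$\operatorname{Ind}\big((\tau_1\tau_2\tau_3)^{-1}G\big)\to\operatorname{Ind}G\to G.\tag{5.3}$$
By Serre duality for $\Lambda$, it gives a triangle
$$\operatorname{RHom}_\Lambda(G,G')\to\operatorname{RHom}_{\mathcal D}(G,G')\to\operatorname{RHom}_\Lambda(G',G)^*[-4].\tag{5.4}$$
In particular, exceptional objects of $D^b(\Lambda)$ are spherical in $\mathcal D$.

*2. Reflection at a sink.* Let $G_j$ be the simples of $\Delta_1$, and let $i$ be a sink. Put $G_i'=G_i[1]$, and for $j\ne i$ let $G_j'$ be the universal extension of $G_j$ by $G_i$. These are the simples of the reflected quiver. We claim that trialities at $(i,1),\dots,(i,r)$ replace $G_j\otimes N_q$ by $G_j'\otimes N_q$, for one $q$ at a time. All these objects are exceptional, so the reduced quivers on the way have no loops.

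Consider the step at $S=G_i\otimes N_q$. This module has projective dimension at most $2$. So (5.4) gives $\operatorname{Ext}^1_{\mathcal D}(\Sigma,S)=\operatorname{Ext}^1_\Lambda(\Sigma,S)$ for every current simple $\Sigma$. Let $N_{q'}$ be the second factor of $\Sigma$.

* If $q'>q$, this group vanishes because $\operatorname{RHom}(N_{q'},N_q)=0$.
* If $q'<q$, it vanishes because $\operatorname{RHom}(G_j',G_i)=0$ for $j\ne i$ and $\operatorname{Hom}(N_{q'},N_q)=0$.
* If $q'=q$, it is $\operatorname{Ext}^1(G_j,G_i)$.

With Lemma 3.4, this proves the claim.

*3. Signs.* We show by induction that the generator at a simple $\Sigma$ is always $+e^{[\Sigma]}\in\mathbb V_\Lambda$. Let $k$ be the vertex of $S$, and let $v$ have a chiral arrow to $k$. By (5.4), all arrows between $v$ and $k$ are chiral arrows $v\to k$. So the form of the current quiver agrees with $\langle\,,\rangle_\Lambda$ on the span of $\alpha_v$ and $\alpha_k$, and (2.3) introduces no sign. For the same reason, the triality creates no loops. Hence no Fermi loop is ever reversed, and all reversals fix the generators.

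It follows that reflecting at the sinks $1,\dots,n$ in turn is a seed with automorphism $U$. It replaces the simples by their images under $\tau_1^{-1}$, which acts on $N$ as $\mathsf c$. Let $t$ be $\ell$ repetitions of this sequence. Then
$$\Phi_t=(\mathsf c^{\ell-1}U\mathsf c^{1-\ell})\cdots(\mathsf cU\mathsf c^{-1})\,U=\mathsf c^\ell\,\mathsf Z^\ell,\qquad T_v^t=\operatorname{Ind}(\tau_1^{-\ell}P_v),$$
where $P_v$ are the indecomposable projective $\Lambda$-modules.

*4. The period.* Every object $G$ of $D^b(\mathbb C\Delta_a)$ satisfies $\tau_a^{-h_a}G\cong G[2]$. Hence
$$\tau_1^{-\ell}P_v\cong\tau_1^{-h_2h_3}P_v[2h_2+2h_3]\cong(\tau_1\tau_2\tau_3)^{-h_2h_3}P_v .$$
By (5.3), $T_v^t\cong T_v$ in $\mathcal C$ for all $v$. Theorem 2.10(4) now gives $\Phi_t(e^\gamma)=\pm e^{\mathsf c^\ell\gamma}$, which is the first statement. The second follows because the $e^\gamma$ generate $\mathbb V_\Lambda$. $\square$

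**Example 5.3.** For $(A_2,A_1,A_1)$, the automorphism $\mathsf Z$ is an element of $PGL_3$. In terms of matrix units, $E_{-\beta_1}=-e_{21}$ and $E_{-\beta_2}=-e_{31}$, while $\mathsf c$ acts by $v_1\mapsto v_2\mapsto v_3\mapsto-v_1$. So $\mathsf Z$ acts by
$$v_3\mapsto v_2\mapsto v_1\mapsto-v_1-v_2-v_3\mapsto v_3$$
and has order $4$. Reversing the orientation in the single class $\beta_2$ changes the characteristic polynomial to $x^3+x^2-x+1$, and the order becomes infinite.
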